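# Transverse Geometric Representatives for $\mu$ of a Point

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sadun represented the point class of $SU(2)$ or $SO(3)$ Donaldson theory by the connections whose curvature is reducible at a point. He conjectured that this set is generically transverse to the moduli spaces. We prove the conjecture. We also extend the representative to every compact simple group, with transversality at all connections of full holonomy. In particular, the Freed–Uhlenbeck generic metrics theorem holds for such connections in every rank. The main step is an argument in differential algebra.

## 1. Background and Statement of Results

Donaldson invariants are computed by intersecting moduli spaces of anti-self-dual (ASD) connections with varieties dual to the $\mu$ classes [DK]. For $SU(2)$ and $SO(3)$, Sadun [S] showed that $-4\mu(p)$ is represented by the set $\nu_p$ of connections for which the components of $F_A^-(p)$ are colinear. He conjectured that, for $k>0$, a generic metric and generic $p$, this set is transverse to the moduli space $\mathcal M_k$, and to $\mathcal M_k$ cut down by the standard Donaldson varieties. The application in [GS] works with a perturbed moduli space.

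In higher rank even the smoothness of the moduli space is an issue. The generic metrics theorem [FU] uses the fact that the Lie algebra has dimension 3. It is still stated for $SU(2)$ and $SO(3)$ in the recent survey [GKMT], and the $SU(N)$ invariants are defined using holonomy perturbations [Kr]. We know of no earlier proof of Sadun's conjecture, or of a generic metrics theorem in higher rank.

Let $X$ be a closed, connected, oriented 4-manifold, and let $G$ be a compact Lie group with finite center. A connection is *irreducible* if its stabilizer is the center, and *full* if its holonomy group is $G$. An ASD connection is *regular* if $d_A^+$ is onto. *Generic* means belonging to a residual set, and metrics carry the $C^\infty$ topology.

Suppose $G$ is connected and simple, of dimension $n$. Choose coordinates $x^1,\dots,x^4$ centered at $p$, and put
$$\Phi_p(A)=\big(F^-_{23},\,F^-_{13},\,F^-_{12},\,\nabla_1F^-_{12},\,\dots,\,\nabla_1^{\,n-3}F^-_{12}\big)(p)\in\mathfrak g^n,$$
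$$\nu_p=\{[A]\mid \operatorname{rank}\Phi_p(A)\le n-2\}.$$
The first three entries determine $F^-(p)$, so for $n=3$ this is Sadun's set. Transversality to $\nu_{p_1}\cap\dots\cap\nu_{p_m}$ will mean that $(\Phi_{p_1},\dots,\Phi_{p_m})$ is transverse to every product of rank strata.

**Theorem 1:** *Let $G$ be compact, connected and simple.*

*(a) $\nu_p$ is a geometric representative of the rational class $p_1$ of the adjoint base point bundle over the space of irreducible connections. For $SU(N)$ this class is $-2N\mu(p)$.*

*(b) Fix distinct points $p_1,\dots,p_m$. For a generic metric, every full ASD connection on every $G$-bundle is regular, and the moduli spaces of full ASD connections are transverse to $\nu_{p_1}\cap\dots\cap\nu_{p_m}$.*

The next two theorems include the irreducible connections that are not full. The case $m=1$ of Theorem 2 is Sadun's conjecture.

**Theorem 2:** *Let $G=SU(2)$ or $SO(3)$, and let $\mathcal M_k$ be the moduli space of irreducible ASD connections of charge $k>0$. If $G=SU(2)$ and $H^1(X;\mathbb Z/2)\neq0$, assume $m\le 2k$.*

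*(a) Given distinct points $p_1,\dots,p_m$, for a generic metric $\mathcal M_k$ is regular and transverse to $\nu_{p_1}\cap\dots\cap\nu_{p_m}$.*

*(b) Fix a generic metric. Let $\mathcal M_k'$ be $\mathcal M_k$, or $\mathcal M_k$ cut down by Donaldson varieties in general position. Then $\mathcal M_k'$ is transverse to $\nu_{p_1}\cap\dots\cap\nu_{p_m}$ for generic $(p_1,\dots,p_m)$.*

*(c) For every $k$, the bound $m\le 2k$ is sharp.*

**Theorem 3:** *Let $X$ be simply connected and let $N\ne7$ be prime. For a generic metric, every irreducible ASD $SU(N)$ connection is regular.*

As in [FU], an obstruction to transversality is a closed self-dual form that is pointwise orthogonal to the curvature. In section 2 we show that, for a generic metric, such a form is orthogonal to the whole holonomy algebra. Section 3 deduces transversality for jets of connections, and section 4 proves Theorem 1. Section 5 treats smaller holonomy groups. It also shows that "full" cannot in general be replaced by "irreducible".

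The result of section 2 is a nonlinear version of Petri's condition. The idea that this condition should hold generically at the level of jets is due to Wendl [W]; see also Doan and Walpuski [DW]. Our proof is different. It uses Kähler differentials of differential fields [J] and a formal version of geometric optics. The stratification by cokernel dimension in section 5 follows [W, DW]. Honda [H] proved related transversality results for harmonic forms, and locally reducible instantons are studied in [FU, KM, Te].

## 2. Closed Forms Orthogonal to the Curvature

Let $K$ be the fraction field of $\mathbb C[[x^1,\dots,x^4]]$. A formal metric is a symmetric matrix $g$ over $\mathbb R[[x]]$ that is positive definite at $0$. Call $g$ *transcendental* if the Taylor coefficients of the $g_{ij}$, $i\le j$, are algebraically independent over $\mathbb Q$. Evaluating at $0$ shows that the series $\partial^Ig_{ij}$ are then algebraically independent too.

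**Theorem 4:** *Let $g$ be transcendental and let $\mathfrak l$ be a finite-dimensional complex Lie algebra. Let $A$ be an $\mathfrak l$-valued 1-form over $K$ with ASD curvature $F$. Let $\phi$ be an $\mathfrak l^*$-valued self-dual 2-form over $K$ with $d_A\phi=0$. Suppose that*
$$\langle\phi_{ij},F_{uv}\rangle=0\quad\text{for all } i,j,u,v. \tag{1}$$
*Then every $\phi_{ij}$ annihilates the $K$-span $\mathfrak k$ of all the derivatives $\nabla_{i_1}\cdots\nabla_{i_r}F_{uv}$, $r\ge0$.*

*Proof:* We differentiate (1) along a formal, highly oscillatory variation of the metric.

*Step 1: Waves.* Every nonzero complex null covector at $0$ is $d\theta(0)$ for some $\theta\in\mathbb C[[x]]$ with $g^{-1}(d\theta,d\theta)=0$, by the formal Cauchy–Kovalevskaya theorem. Choose four such phases whose differentials at $0$ form a basis and are pairwise non-orthogonal.

Let $\theta$ be one of them, let $\xi=d\theta$, and let $V$ be the dual vector field. Since $\xi$ is closed and null, $\nabla_V\xi=0$. Introduce indeterminates $\eta_1,\dots,\eta_4,s,t$, and the Laurent series spaces
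$$S=K(\eta)((s)),\qquad T=S((t)).$$
Make these into modules over the ring of differential operators $\mathcal D=K[\partial_1,\dots,\partial_4]$ by letting $\partial_i$ act as
$$\partial_i+\eta_i/s\ \text{ on }S,\qquad \partial_i+\eta_i/s+\xi_i/t\ \text{ on }T.$$
Thus an element of $T$ is the amplitude of a wave $\exp(\eta\cdot x/s+\theta/t)$. We write $O(t^r)$ for elements of $t^rS[[t]]$. We need two facts.

(i) *Every nonzero $P\in\mathcal D$ acts bijectively on $T$.* On $S$, the leading coefficient of $P$ in $s$ is its principal symbol at $\eta$. This is nonzero, so a geometric series inverts $P$ on $S$. On $T$, the operator $P$ is a polynomial in $1/t$ whose leading coefficient is a nonzero element of $\mathcal D$. That coefficient is invertible on $S$, so $P$ is invertible on $T$.

(ii) *A matrix operator $\Box$ of Laplace type acts bijectively on $T^d$, and $\Box u=O(t^r)$ implies $u=O(t^{r+1})$.* Since $\xi$ is null, $\Box$ acts as $-t^{-1}(2\partial_V+C)+O(1)$, for some matrix $C$ over $K$. The transport operator $2\partial_V+C$ is bijective on $S^d$, because its leading coefficient in $s$ is $2\eta(V)\neq0$.

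*Step 2: Variations.* We claim that for every symmetric matrix $h$ over $T$ there is a derivation $\delta:K\to T$ that commutes with the $\partial_i$ and has $\delta g=h$.

The space $\Omega$ of Kähler differentials of $K$ over $\mathbb Q$ is a $\mathcal D$-module, with $\partial_i(f\,\mathrm d f')=\partial_if\,\mathrm df'+f\,\mathrm d\partial_if'$. In characteristic zero, algebraically independent elements have linearly independent differentials. So the $\mathrm dg_{ij}$, $i\le j$, freely generate a $\mathcal D$-submodule of $\Omega$. Map it to $T$ by $\mathrm dg_{ij}\mapsto h_{ij}$. It suffices to extend this map to $\Omega$, and hence to show that $T$ is an injective $\mathcal D$-module.

We check Baer's criterion. Let $f$ be a homomorphism from a nonzero left ideal to $T$. Pick $P\neq0$ in the ideal, and use (i) to solve $Pu=f(P)$. The ring $\mathcal D$ is a Noetherian domain, so it satisfies the Ore condition. For $P'$ in the ideal we can therefore write $RP'=R'P$ with $R\ne0$. Then $Rf(P')=R'f(P)=RP'u$, and (i) gives $f(P')=P'u$. This proves the claim.

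Note that $\delta$ kills $\mathbb C$, by (i) applied to $\partial_1$. So any identity among $g,A,\phi$ and the phases may be linearized by applying $\delta$.

*Step 3: The variation of the curvature.* Let $P_\pm$ be the projections onto $\Lambda^\pm$. The linearization of $P_+$ in the metric, restricted to $\Lambda^-$, can be any element of $\operatorname{Hom}(\Lambda^-,\Lambda^+)$ [DK, §1.1].

Choose a self-dual form $\beta$ with $\nabla_V\beta=0$ and $\omega=\xi\wedge\iota_V\beta\neq0$. This is possible because $\beta(0)$ may be prescribed. In an oriented orthonormal frame with $\xi(0)$ proportional to $e^1+ie^2$, take $\beta(0)=e^{13}+e^{42}$. We have $\nabla_V\omega=0$.

Fix indices $i,j$. Choose $h$, with entries in $K\subset T$, so that $(\delta P_+)\sigma=\sigma_{ij}\beta$ for $\sigma\in\Lambda^-$. In particular $\delta g=O(1)$.

By (ii) we can solve $d_A^*d_Aw=d_A^*\delta A$. Put $a=\delta A-d_Aw$. For an $\mathfrak l$-valued or $\mathfrak l^*$-valued quantity $e$, put $\dot e=\delta e+w\cdot e$. Then
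$$d_A^*a=0,\qquad \dot F=d_Aa,\qquad (\nabla_ue)^{\cdot}=\nabla_u\dot e+a_u\cdot e,$$
and the Leibniz rule holds for the pairing of $\mathfrak l^*$ with $\mathfrak l$. Linearizing $P_+F=0$ gives
$$P_+\dot F=-\beta F_{ij}. \tag{2}$$
Hence $(2d_A^*P_+d_A+d_Ad_A^*)a=O(t^{-1})$, and (ii) gives $a=O(1)$. It follows that $\dot F=O(t^{-1})$ and $d_A\dot F=[F\wedge a]=O(1)$.

By (2), $*\dot F=-\dot F-2\beta F_{ij}$, so $d_A^*\dot F=-2d_A^*(\beta F_{ij})+O(1)$. The leading terms of $d_A$ and $d_A^*$ are $t^{-1}\xi\wedge$ and $-t^{-1}\iota_V$. The Hodge Laplacian therefore satisfies
$$\Delta_A\dot F=2t^{-2}\omega F_{ij}+O(t^{-1}).$$
On the other hand, $\Delta_A$ acts as $-t^{-1}(2\nabla_V+\operatorname{div}V)+O(1)$. Since $\nabla_V\omega=0$ and transport operators are bijective on $S^d$, we get
$$\dot F=t^{-1}\omega\,y+O(1),\qquad (2\nabla_V+\operatorname{div}V)\,y=-2F_{ij},\qquad y\in\mathfrak l\otimes S. \tag{3}$$

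Write $y=\sum_{r\ge0}s^{r+1}y_r$. With the ordinary action of $\nabla_V$ on $\mathfrak l\otimes K(\eta)$, the transport equation reads
$$\eta(V)y_0=-F_{ij},\qquad 2\eta(V)y_{r+1}=-(2\nabla_V+\operatorname{div}V)y_r .$$
So $y_r$ is a nonzero multiple of $\nabla_V^rF_{ij}$ plus a combination of the lower derivatives. Consequently, for $\psi\in\mathfrak l^*\otimes K$,
$$\langle\psi,y\rangle=0\quad\Longrightarrow\quad\langle\psi,\nabla_V^rF_{ij}\rangle=0\ \text{ for all }r. \tag{4}$$

*Step 4: One null direction generates $\mathfrak k$.* Let $E_\theta$ be the $K$-span of all the $\nabla_V^rF_{uv}$. Let $\theta'$ be another of the four phases, with vector field $V'$. We show that $E_\theta\subset E_{\theta'}$.

Linearizing the equation for $\theta'$ gives $2\partial_{V'}\delta\theta'=h(V',V')$. Since $\xi(V')\ne0$, this gives $\delta\theta'=O(t)$, and hence $\delta V'=O(1)$.

Choose $u,v$ with $\omega_{uv}\neq0$, and put $e_r=\nabla_{V'}^rF_{uv}$. Because $a$ and $\delta V'$ are $O(1)$, we have $\dot e_{r+1}=\nabla_{V'}\dot e_r+O(1)$. By (3) and induction,
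$$\dot e_r=t^{-r-1}\xi(V')^r\omega_{uv}\,y+O(t^{-r}).$$

Suppose $\psi\in\mathfrak l^*\otimes K$ annihilates $E_{\theta'}$. Then $\langle\psi,\dot e_r\rangle=-\langle\dot\psi,e_r\rangle$ for all $r$. The order of the pole of the right side in $t$ is at most that of $\dot\psi$, which does not depend on $r$. Taking $r$ large gives $\langle\psi,y\rangle=0$. Since $i,j$ were arbitrary, (4) shows that $\psi$ annihilates $E_\theta$.

By symmetry the four spaces $E_\theta$ coincide. Their common value contains the $F_{uv}$ and is invariant under covariant differentiation along four independent vector fields. So $E_\theta=\mathfrak k$.

*Step 5: The variation of $\phi$.* Linearizing $d_A\phi=0$ and $P_-\phi=0$ gives $d_A\dot\phi=O(1)$ and $P_-\dot\phi=O(1)$. Thus $d_A^*\dot\phi=O(t^{-1})$ and $\Delta_A\dot\phi=O(t^{-2})$. By (ii), $\dot\phi=O(t^{-1})$. The equation $d_A\dot\phi=O(1)$ now gives $\xi\wedge\dot\phi=O(1)$.

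Linearize (1) and wedge with $\xi$:
$$\langle\xi\wedge\dot\phi,F_{uv}\rangle+\langle\xi\wedge\phi,\dot F_{uv}\rangle=0 .$$
The coefficient of $t^{-1}$ is $\omega_{uv}\langle\xi\wedge\phi,y\rangle$, so $\langle\xi\wedge\phi,y\rangle=0$. By (4) and Step 4, the components of $\xi\wedge\phi$ annihilate $\mathfrak k$.

Thus for $e\in\mathfrak k$ the 2-form $\langle\phi,e\rangle$ has zero wedge product with each of four independent covectors. It therefore vanishes. QED.

## 3. Transversality for Jets of Connections

Fix a countable dense subset of $X$, and a chart centered at each of its points. Call a metric *good* if its Taylor series is transcendental at each of these points. This amounts to countably many open dense conditions, so good metrics are generic.

We first need a unique continuation lemma. The method is that of Agmon and Nirenberg, as used in [DK, §4.3].

**Lemma 1:** *Let $A$ be a smooth connection with ASD curvature on a real vector bundle over $X$, not necessarily preserving a metric. A parallel section over a small ball extends to a parallel section over the universal cover.*

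*Proof:* Fix $\rho$ less than the injectivity radius. By continuation along paths, it suffices to extend a parallel section $\sigma$ from a neighborhood of $x$ to the ball $B_\rho(x)$.

Trivialize the bundle by radial parallel transport and extend $\sigma$ as a constant. Then $b=d_A\sigma$ has no radial component and vanishes for small radius $r$. Moreover $d_Ab=F\sigma$ is ASD. Viewed as a path of 1-forms on $S^3$, the form $b$ therefore satisfies
$$b'=Bb+Rb.$$
Here $R$ has order zero, and $B=\pm*_rd$ is symmetric for the $L^2$ product of the sphere of radius $r$.

Suppose $I=\|b\|^2$ vanishes at $r_0>0$ and is positive on $(r_0,r_1]$. Put $\kappa=\langle Bb,b\rangle/I$ and $z=Bb-\kappa b$. We have $I'=2\kappa I+O(I)$. The quantity $\langle Bb,b\rangle=\pm\int b\wedge db$ does not involve the metric, so its derivative is $2\langle Bb,b'\rangle$. Hence
$$\kappa'=2\big(\|z\|^2+\langle z,Rb\rangle\big)/I+O(|\kappa|)\ \ge\ -C(1+|\kappa|).$$
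Integrating backwards from $r_1$ shows that $\kappa$, and hence $(\log I)'$, is bounded above on $(r_0,r_1]$. This contradicts $I(r_0)=0$. So $b=0$. QED.

Say that a connection *spans* if its curvature components and their iterated covariant derivatives span the adjoint bundle on a dense open set.

**Lemma 2:** *(a) A full ASD connection spans.*

*(b) Let $g$ be good, and let $A$ be a smooth spanning ASD connection over an open set, with any structure group. Then a closed self-dual coadjoint-valued form $\phi$ satisfying (1) is zero.*

*Proof:* (a) The dimension of the span is bounded and lower semicontinuous, so it is locally constant on a dense open set. Over a small ball in that set, the span is a parallel subbundle.

The orthogonal projection $\pi$ onto its complement extends to the universal cover, by Lemma 1. The form $\pi F$ is closed and ASD, and it vanishes on a ball. By Aronszajn's unique continuation theorem it vanishes everywhere. By the Ambrose–Singer theorem, $\pi$ kills the holonomy algebra. So $\pi=0$.

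(b) Apply Theorem 4 to the Taylor series at those points of our countable set where the derivatives span. It shows that $\phi$ vanishes on a dense set. QED.

Now fix distinct points $p_1,\dots,p_m$, and a small hypersurface $Y_i=\{x^4=0\}$ through each $p_i$.

**Lemma 3:** *Let $W$ be a vector bundle with a connection $A$. Let $\phi$ be a distribution on $\Omega^+(W)$ supported at the $p_i$. Let $\tau(a)$ be a linear function of finite jets, at the $p_i$, of the pullbacks of $a\in\Omega^1(W)$ to the $Y_i$. If $\phi(d_A^+a)+\tau(a)=0$ for all $a$, then $\phi=0$ and $\tau=0$.*

*Proof:* Adding $(x^4)^{r+1}\alpha$ to $a$ does not change $\tau(a)$. To leading order it changes $d_A^+a$ by $(r+1)(x^4)^r(dx^4\wedge\alpha)^+$. The map $\alpha\mapsto(dx^4\wedge\alpha)^+$ is onto. By successive corrections we can thus make $d_A^+a$ agree with any given $\sigma\in\Omega^+(W)$ to any finite order at the $p_i$. So $\phi(\sigma)+\tau(a)=0$ for all $\sigma$ and $a$. QED.

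We use Sard's theorem in the following form.

(S) *Let $\mathcal E(g,\cdot)$ be a smooth family of Fredholm maps between separable Hilbert spaces. Suppose the total derivative of $\mathcal E$ is onto at a zero $(g_0,x_0)$. Then this point has a neighborhood $\mathcal O$ such that the metrics for which $\mathcal E(g,\cdot)$ has a degenerate zero in $\mathcal O$ form a nowhere dense set.*

Here a zero is degenerate if the derivative in $x$ is not onto. To prove (S), note that finitely many metric directions $h_j$ suffice for surjectivity throughout a neighborhood. Sard's theorem for the families $g+\sum c_jh_j$ shows that the set in question has empty interior. Local properness of Fredholm maps makes it closed, for a suitable closed $\mathcal O$.

Let $J$ be the finite-dimensional space of $r$-jets, at the $p_i$, of connections over the $Y_i$.

**Theorem 5:** *Let $G$ be compact with finite center, not necessarily connected. Fix a $G$-bundle and a gauge-invariant submanifold $Z\subset J$. For a generic metric, every full ASD connection is regular, and the jet map from the full ASD connections to $J$ is transverse to $Z$.*

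*Proof:* Let $g$ be good, and let $A$ be a full ASD connection whose jet lies in $Z$. We may take $A$ smooth. Let $z$ be a local defining map for $Z$. Put $\mathcal E=(F^+,z)$ on a Coulomb slice through $A$, in a Sobolev space of high order. Gauge directions lie in the kernel of the derivative, so we may ignore the slice condition when testing surjectivity.

If the total derivative is not onto, there are a distribution $\phi$ and a covector $\tau$ on $J$, not both zero, with
$$\phi(d_A^+a+\gamma F)+\tau(a)=0$$
for all $a$ and all sections $\gamma$ of $\operatorname{Hom}(\Lambda^-,\Lambda^+)$.

Work first away from the $p_i$. Varying $a$ gives $d_A\phi=0$, so $\phi$ is smooth there by ellipticity. Varying $\gamma$ gives (1). By Lemma 2, $\phi$ is supported at the $p_i$. Lemma 3 then gives $\phi=\tau=0$, a contradiction.

So (S) applies at every such pair $(g,A)$. The space of pairs is second countable, so countably many of the resulting neighborhoods cover all of these pairs. Discard the corresponding nowhere dense sets, along with the metrics that are not good. Running the same argument with $Z=J$ gives regularity at all full ASD connections. QED.

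## 4. Evaluation of $\mu(p)$

We now prove Theorem 1.

The map $\Phi_p$ is a submersion on the space of connections. Variations $a$ that vanish at $p$ change its first three entries arbitrarily. For $r\ge1$, the variation $(x^1)^{r+1}\alpha$ fixes the entries preceding $\nabla_1^rF^-_{12}$ and changes that entry arbitrarily.

Let $R$ be the set of real $n\times n$ matrices of corank at least 2, with $O(n)$ acting on the left. The corank 2 stratum has codimension 4. Its normal space $\operatorname{Hom}(\ker,\operatorname{coker})$ is canonically oriented, since both spaces have even dimension. The next stratum has codimension 9. So $R$ defines an equivariant class in $H^4(BO(n);\mathbb Q)=\mathbb Q\,p_1$.

The value of this class is classical, and it can be read off from [S]. Restrict to $SO(3)$ and to the matrices $\operatorname{diag}(M,I_{n-3})$, where $M$ is $3\times3$. This slice is invariant and transverse to the strata. It meets $R$ in the set where $M$ has rank at most 1. By [S, Theorem 2], that set, suitably oriented, represents $p_1$. Hence so does $R$. Pulling back by the equivariant submersion $\Phi_p$ proves (a). For $SU(N)$ we use $p_1(\operatorname{ad})=-2Nc_2$.

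On ASD connections $F^-=F$. There $\Phi_p$ agrees with the map defined using $F$ in place of $F^-$. That map depends only on a jet of the connection along $\{x^4=0\}$, and the argument above shows that it is a submersion on the space of such jets. So each product of rank strata pulls back to a gauge-invariant submanifold of $J$. Apply Theorem 5 to these submanifolds, for each of the countably many $G$-bundles. This proves (b), and completes the proof of Theorem 1.

## 5. Transversality at Smaller Holonomy Groups

Let $H$ be a compact group with finite center, and let $Q$ be an $H$-bundle whose moduli space has expected dimension $d_Q$. Let $W$ be an orthogonal representation of $H$ on which $\mathfrak h$ acts irreducibly and nontrivially. We also write $W$ for the associated bundle.

For $A$ in a gauge-invariant open set, let $\ell_A$ be an equivariant family of linear maps from $\Omega^1(W)$ to spaces of a fixed finite dimension. Assume that $\ell_Ab$ depends smoothly on finite jets of $A$ and $b$ along the $Y_i$ at the $p_i$, and that $\ell_Ad_A=0$. The choice $\ell=0$ is allowed. Put
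$$Lb=(d_A^*b,\ d_A^+b,\ \ell_Ab).$$

**Theorem 6:** *Suppose $\operatorname{ind}L\ge d_Q$. For a generic metric, $L$ is onto at every full ASD connection on $Q$ where it is defined.*

*Proof:* By Theorem 5 we need only consider pairs $(g,A)$ with $g$ good and $A$ regular. Suppose $L$ has a cokernel of dimension $c\ge1$ at such a pair. Then $\dim\ker L>d_Q$.

Finite-dimensional reduction gives a smooth map $\Theta$ from nearby pairs to $\operatorname{Hom}(\ker L,\operatorname{coker}L)$. It vanishes where the cokernel still has dimension $c$, and its derivative is induced by the variation $\dot L$. Fix a functional $\zeta\neq0$ that annihilates the image of $L$.

We claim that $(F^+,\zeta\circ\Theta)$ has surjective total derivative. Its index is negative, so the claim and (S) show that it has no nearby zeros for generic $g$. A countable covering, for each $c$, then proves the theorem.

If the claim fails, there is a nonzero $b\in\ker L$ such that $\zeta(\dot Lb)=0$ for all variations $(\gamma,a)$ with $d_A^+a+\gamma F=0$. Gauge variations may be included here, by equivariance.

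We have $Ld_Av=(d_A^*d_Av,0,0)$, and $d_A^*d_A$ is invertible on $W$. So $\zeta$ has the form $(0,\phi,\tau)$, and
$$\phi\big(\gamma\,d_Ab+(a\wedge b)^+\big)+\tau(\dot\ell b)=0\quad\text{whenever}\quad d_A^+a+\gamma F=0 .$$
The terms involving $a$ vanish on $\ker d_A^+$, and $d_A^+$ is onto for $\mathfrak h$-valued forms. So there is a distribution $\psi$ such that, for all $a$ and $\gamma$,
$$\psi(d_A^+a)+\phi\big((a\wedge b)^+\big)+\tau(\dot\ell b)=0,\qquad \psi(\gamma F)+\phi(\gamma\,d_Ab)=0. \tag{5}$$

Regard $\hat A=(A,b)$ as a connection with structure group $H\ltimes W$. Its curvature $(F,d_Ab)$ is ASD. Away from the $p_i$, the first equation in (5) and the equation $\zeta L=0$ say that $(\psi,\phi)$ is $d_{\hat A}$-closed. The second equation in (5) is condition (1) for $\hat A$.

Next we check that $\hat A$ spans. On a dense open set, its curvature and derivatives span a parallel bundle of subalgebras $\mathfrak k\subset\mathfrak h\ltimes W$. These map onto $\mathfrak h$, by Lemma 2(a). So $\mathfrak k\cap W$ is $\mathfrak h$-invariant, and equals $W$ or $0$.

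Suppose it is $0$ over some ball. Then $\mathfrak k$ is the graph of a cocycle $\mathfrak h\to W$. The Casimir operator is invertible on $W$, so $H^1(\mathfrak h,W)=0$. Thus $\mathfrak k$ is the stabilizer of a unique point $u$ of the affine space $W$. This point is parallel, which means that $d_Au+b=0$.

Equivalently, $(u,1)$ is a parallel section of $W\oplus\mathbb R$ for the connection $\hat A$. By Lemma 1 it extends to the universal cover. The bundle $W$ has no nonzero parallel sections there, so $u$ descends to $X$. Then $b=-d_Au$ and $d_A^*b=0$, which forces $b=0$, a contradiction.

So $\hat A$ spans, and Lemma 2(b) shows that $\phi$ is supported at the $p_i$. Lemma 3 gives $\zeta=0$. This contradiction proves the claim. QED.

*Proof of Theorem 2:* Since $k>0$, no connection is flat. An irreducible connection that is not full then has holonomy group $H$, the normalizer of a circle. For $SO(3)$ this normalizer has nontrivial center, so no irreducible connection arises in this way. For $SU(2)$ such a connection requires $H^1(X;\mathbb Z/2)\ne0$. In all other cases (a) follows from Theorem 1.

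So let $G=SU(2)$, and let $A$ be a full ASD connection on one of the countably many $H$-bundles $Q$. The adjoint $SU(2)$ bundle splits as $\lambda\oplus W$, where $\lambda$ is a nontrivial flat real line bundle. The center of $H$ is finite, so Theorem 5 applies. For a generic metric it gives $H^2_+(X;\lambda)=0$ and
$$d_Q=-(1-b_1+b_+)\ge0.$$

Tangent vectors to the moduli space of $Q$ are closed $\lambda$-valued 1-forms, so they do not change $F$. Transversality to the submanifold $\{F|_{Y_i}(p_i)=0\}$ of $J$ therefore means that this submanifold is missed. Thus $F|_{Y_i}(p_i)=\omega_i\otimes e_i$ has rank exactly 1.

The normal space to the rank 1 stratum is the 4-dimensional space $(\Lambda^2T^*_{p_i}Y_i/\omega_i)\otimes W_{p_i}$. Let $\ell_Ab$ consist of the classes of $d_Ab$ in these $m$ spaces. Then $\ell_Ad_A=0$. The full $SU(2)$ deformation operator has index $8k+3d_Q$, so
$$\operatorname{ind}L=8k+2d_Q-4m\ \ge\ d_Q .$$
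By Theorem 6, $L$ is onto for a generic metric. Together with $H^2_+(X;\lambda)=0$, this gives regularity and transversality at $A$, and proves (a).

For (b), choose a countable dense set of $m$-tuples, and a metric for which (a) holds at all of them. We obtain countably many submanifolds of $\mathcal M_k$ by intersecting with the corresponding rank strata. General position means that the Donaldson varieties are transverse to these submanifolds and to $\mathcal M_k$. The standard construction allows transversality to any countable family [DK, §5.2].

Then $\mathcal M_k'$ has the required transversality at a dense set of tuples. The pairs in $\mathcal M'_k\times X^m$ at which transversality fails form a $\sigma$-compact set. Its projection to $X^m$ is an $F_\sigma$ set with dense complement, and so is meager.

For (c), take $X=(S^1\times S^3)\,\#\,k\overline{\mathbb{CP}}{}^2$. Let $Q$ be flat over the first summand, with holonomy outside the circle, and induced from the Hopf bundle over each of the other summands. The associated $SU(2)$ bundle has charge $k$.

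The double cover of $X$ is negative definite, so $H^2_+(X;\lambda)=0$. The ASD equation on $Q$ is affine linear, and so has a solution for every metric. This solution has holonomy $H$, and it lies in every $\nu_p$. Since $\mathcal M_k$ has dimension $8k$, it cannot be transverse to the intersection of $2k+1$ of these sets. QED.

*Proof of Theorem 3:* The holonomy group $H$ is connected and acts irreducibly on $\mathbb C^N$, so it is compact and semisimple. We use a theorem of Gabber [Ka, Theorem 1.6]: an irreducible semisimple subalgebra of $\mathfrak{sl}_N$, with $N$ prime, is $\mathfrak{sl}_N$, $\mathfrak{so}_N$, the image of $\mathfrak{sl}_2$, or, when $N=7$, $\mathfrak g_2$.

So either $H=SU(N)$, or $N$ is odd and $H$ is $SO(N)$ or $SO(3)$. By Theorem 5 the connection is generically regular as an $H$-connection, and $d_Q\ge0$. By Theorem 6 with $\ell=0$, it remains to check that each irreducible summand $W$ of $\mathfrak{su}(N)/\mathfrak h$ has index at least $d_Q$.

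That index is $-2p_1(W)-c\dim W$, where $c=1+b_+$. Let $q$ be $-2p_1$ of the standard vector bundle of $H$.

For $H=SO(N)$ we have $W=\operatorname{Sym}^2_0\mathbb R^N$, and
$$d_Q=(N-2)q-\tfrac12N(N-1)c,\qquad \operatorname{ind}L-d_Q=4q-(N-1)c.$$
The inequality $d_Q\ge0$ gives $q\ge(N-1)c/2$, so $\operatorname{ind}L\ge d_Q$.

For $H=SO(3)$ the summands have dimension $2j+1$ with $j\ge2$, and $d_Q=q-3c\ge 0$. Then
$$\operatorname{ind}L=(2j+1)\big(\tfrac16j(j+1)q-c\big)\ge5(q-c)\ge d_Q.$$
QED.

Some hypothesis on the holonomy is necessary even for regularity. Let $\pi_1(X)$ be the quaternion group, and let $E_0$ be the flat bundle given by its inclusion in $SU(2)$. Every nontrivial flat real line bundle $\lambda$ has $\dim H^2_+(X;\lambda)=1+b_+>0$.

By Taubes [Ta], every metric admits an irreducible ASD connection on an $SU(2)$ bundle $E_1$ of large charge. For a generic metric this connection is full, since Theorem 5 excludes holonomy in the normalizer of a circle. The induced $SU(4)$ connection on $E_0\otimes E_1$ is then ASD, irreducible and not flat. It is not regular, because its adjoint bundle contains $\mathfrak{su}(E_0)$, a sum of three such line bundles.

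For simply connected $X$, we have not determined whether Theorem 3 holds when $N$ is composite or equal to 7. Theorem 1 covers the full connections in those cases.
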